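\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{hypK}{Hypothesis K}
\newtheorem*{hypD}{Hypothesis D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eb}{\mathsf{eb}}
\newcommand{\ct}{\mathsf{ct}}
\newcommand{\pack}{\mathsf{pack}}
\newcommand{\Key}{\textsc{Key}}
\newcommand{\Dist}{\textsc{Dist}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\wone}{\mathsf{W}[1]}

\title{On worst-case optimal joins under functional dependencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

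\begin{document}
\maketitle

\begin{abstract}
A join algorithm is worst-case optimal if its running time is essentially the
size of the input plus the size of the largest output that the known
constraints allow. Such algorithms exist for cardinality constraints. Whether
they exist under functional dependencies, where the largest output is described
by the entropic bound, was asked by Abo Khamis, Ngo and Suciu in 2017.

We give a conditional negative answer that excludes even an arbitrary polynomial
overhead. For every constant $c$ there is a join query with functional
dependencies whose emptiness cannot be decided in time $O((N+B)^c)$, where $N$
is the input size and $B$ is the entropic bound. We assume that recovering the
binary key of a module knapsack from an encryption of that key takes exponential
time in the worst case, with an exponent well below that of the known attacks.
Under a corresponding assumption on the pseudorandomness of module knapsacks, we
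obtain the same lower bound for computing any model of a Datalog rule. Hence
PANDA cannot be extended from Shannon inequalities to all information
inequalities. Both results rest on a new, unconditional size bound.
\end{abstract}

\section{Introduction}

Bounds on the size of query results have shaped the theory of join evaluation.
If only the cardinalities of the relations are known, then the largest possible
output is given by the AGM bound~\cite{AGM13}, and there are algorithms that run
within this bound~\cite{NPRR18,Veldhuizen14}. They are called \emph{worst-case
optimal}, and they are now part of several database systems~\cite{Ngo18}.

Usually more is known about a database than its cardinalities. Nearly every
schema has keys or other functional dependencies, and these can make the output
much smaller. Gottlob, Lee, Valiant and Valiant~\cite{GLVV12} introduced two
bounds for this setting. The \emph{entropic bound} takes all information
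inequalities into account and is asymptotically tight~\cite{GT17,ANS17}. The
\emph{polymatroid bound} uses only Shannon's inequalities. It is the second
bound that algorithms achieve, most notably PANDA~\cite{ANS16,ANS17,ANS25}, which
also handles degree constraints and disjunctive Datalog rules. This gives
worst-case optimal algorithms whenever the two bounds agree, as they do for
joins under simple dependencies or acyclic constraints~\cite{GLVV12,Ngo18}.

In general, however, the bounds differ by a polynomial factor. Having shown
this, Abo Khamis, Ngo and Suciu~\cite{ANS17} asked whether some algorithm
matches the entropic bound under functional dependencies or degree constraints.
They later asked whether PANDA can be generalized to the bounds that come from
non-Shannon inequalities~\cite{ANS25}. Recently, Mengel and
Romashchenko~\cite{MR26} extended the separation to acyclic dependencies with
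projection, and they note that there is still no worst-case optimal algorithm for
general dependencies.

These separations compare two bounds and do not limit algorithms. Indeed, the
separating queries contain an atom that determines all variables, so they can be
evaluated in linear time. The recent proofs that information inequalities are
undecidable~\cite{Und26a,Und26b} do not limit algorithms either, since an
algorithm can meet a bound without computing it. Conditional lower bounds under
functional dependencies are known for tasks such as enumeration and direct
access~\cite{CK20,CCM26}. To our knowledge, no previous result puts the time for
evaluating a join above its input size plus its worst-case output size.

The aim of this paper is to prove such a result. The usual reductions from
clique-like problems do not help. They remain valid when the input graph is
complete, and then the output is as large as the search space. We need a hard
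search problem that has few solutions \emph{on every input}. Moreover, the reason
for this must be expressible by functional dependencies on small relations.

We find such a problem among the module knapsacks of lattice cryptography. A
short counting argument, which adds up rotated solutions, shows that it has few
solutions. Our main technical work is to carry out this argument in an arbitrary
database, where the relations need not come from any group and values from
different answers cannot be added. For this we combine three known tools: the
copy lemma of Zhang and Yeung~\cite{ZY98,DFZ11}, conditioning on a random number
of variables as in correlation rounding~\cite{RT12}, and the encoding of a sum by
masked summands from secure computation~\cite{FKN94}.

Our lower bounds are conditional on two hypotheses, stated in
Section~\ref{sec:prelims}. Some assumption is unavoidable at present, because the
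lower bound for joins implies $\FPT\neq\wone$. We do not know how to derive it
from $\FPT\ne\wone$ alone.

\medskip\noindent
\textbf{Summary of results and organisation of the paper.}
Section~\ref{sec:prelims} fixes notation and hypotheses. We then show the following.
\begin{itemize}
\item \emph{Queries for module knapsacks.} In Section~\ref{sec:queries} we define,
for every power of two $r$, a self-join-free query $Q_r$ with functional
dependencies. On a database of size $r^{O(n)}$ it searches among $2^{rn}$ keys.

\item \emph{An unconditional size bound.} In Section~\ref{sec:bound} we prove that
the entropic bound of $Q_r$ for the same constraints is only $r^{O(n)}$.

\item \emph{No worst-case optimal join algorithm.} In Section~\ref{sec:joins} we
conclude, under a worst-case hypothesis on key recovery, that no fixed polynomial
in the input size and the entropic bound suffices to decide the emptiness of all
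joins. This answers the question of~\cite{ANS17}.

\item \emph{No entropic version of PANDA.} In Section~\ref{sec:rules} we prove the
same for computing a model of a rule with a single head. Here we assume that the
module knapsack function is pseudorandom, and no key is encrypted under itself.
This answers the question of~\cite{ANS25}.
\end{itemize}
Section~\ref{sec:conclusion} relates the hypotheses to lattice cryptography and
lists open questions.

\section{Preliminaries}\label{sec:prelims}

We write $[k]=\{1,\dots,k\}$. Logarithms are binary.

\smallskip\noindent
\textbf{Queries and constraints.}
A \emph{join query} $Q$ is a set of atoms. In this paper all atoms have different
relation symbols. The set $Q(\D)$ of \emph{answers} on a database $\D$ consists of
the assignments to all variables that satisfy every atom. We write $\|\D\|$ for the
number of tuples of $\D$. A \emph{cardinality constraint} bounds the size of one
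relation. A \emph{functional dependency} $U\to v$ belongs to an atom that contains
$U\cup\{v\}$. It requires that tuples of this relation that agree on $U$ also agree
on $v$. Both are special cases of degree constraints, so our lower bounds apply to
those as well.

For a set $V$ of variables, a \emph{model} of the rule $\mathit{Ans}(V)\leftarrow Q$
on $\D$ is any relation that contains the projection $\pi_V(Q(\D))$. This is the
single-head case of the disjunctive Datalog rules of~\cite{ANS17}. PANDA computes a
model within the polymatroid bound for $V$, up to the input size and polylogarithmic
factors.

\smallskip\noindent
\textbf{Entropy.}
All random variables have finite support. We write $H$ for entropy and $I$ for
mutual information, and we use the chain rule and submodularity without comment. A
random assignment $\omega$ to the variables of $Q$ turns each variable into a
random variable. It \emph{obeys} $U\to v$ if any two assignments in its support
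that agree on $U$ agree on $v$.

Let $\Sigma$ be a set of constraints. The \emph{entropic bound} $\eb_V(Q,\Sigma)$ is
the supremum of $2^{H(V)}$ over all random assignments that obey the dependencies
of $\Sigma$ and in which each atom with cardinality bound $N$ has entropy at most
$\log N$. We omit $V$ if it contains all variables. If $\D$ satisfies $\Sigma$, then
$|\pi_V(Q(\D))|\le\eb_V(Q,\Sigma)$: choose one answer for each value of $V$ and take
the uniform distribution.

\smallskip\noindent
\textbf{Optimal algorithms.}
The query and its dependencies are fixed. The input consists of the cardinality
bounds and a database $\D$ that satisfies all constraints $\Sigma$. Algorithms run on a
random access machine and may be randomized, with error probability at most $1/3$.

\begin{definition}[$c$-optimal]
Let $c\ge1$. An algorithm for $Q$ is \emph{$c$-optimal} if it runs in time
$O((\|\D\|+\eb(Q,\Sigma))^c)$. For a rule with head variables $V$ we use $\eb_V$
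instead of $\eb$. The algorithm and the hidden constant may depend arbitrarily on $Q$.
\end{definition}

A worst-case optimal algorithm~\cite{Ngo18} runs in time
$\|\D\|+\sup_{\D'\models\Sigma}|Q(\D')|$ up to logarithmic factors. In particular it
is $2$-optimal.

\smallskip\noindent
\textbf{Module knapsacks.}
Let $r\ge2$ be a power of two, $R=\Z[\zeta]/(\zeta^r+1)$ and $R_q=R/qR$. We identify
a vector over $R$ with the integer vector of its coefficients in the basis
$1,\zeta,\dots,\zeta^{r-1}$, and norms refer to this vector. Multiplication by $\zeta$
permutes the coefficients up to sign, so it preserves norms. A vector is
\emph{binary} if all its coefficients are $0$ or $1$. We regard $\Z_q^m$ as the set of
constant vectors in $R_q^m$, and we write $\ct(y)\in\Z_q^m$ for the constant term of
$y\in R_q^m$. Note that
\begin{equation}\label{eq:const}
 y\in\Z_q^m \quad\Longleftrightarrow\quad \ct(\zeta^jy)=0\ \text{ for all } 0<|j|<r .
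\end{equation}

A \emph{parameter triple} $(r,\ell,q)$ consists of such an $r$ and positive integers
with $2^\ell\le q\le4^\ell$. The triple is fixed while $n$ grows, and
$m=\lceil rn/\ell\rceil$. For binary $x\in R^n$, list its $rn$ bits entry by entry,
fill up with zeros, and cut the list into $m$ numbers of $\ell$ bits. The result is
$\pack(x)\in\Z_q^m$. We consider two problems.

\begin{center}
\fbox{\begin{tabular}{lp{11.2cm}}
\multicolumn{2}{l}{$\Key(r,\ell,q)$}\\\hline
INPUT: & A matrix $A\in R_q^{m\times n}$ and a vector $y\in R_q^m$.\\
TASK: & Find a binary $x\in R^n$ with $Ax+\pack(x)=y$, if there is one.
\end{tabular}}

\medskip
\fbox{\begin{tabular}{lp{11.2cm}}
\multicolumn{2}{l}{$\Dist(r,\ell,q)$}\\\hline
INPUT: & A uniformly random $A\in R_q^{m\times n}$ and a vector $y$. Either $y=Ax$ for a
uniformly random binary $x$, or $y$ is uniform in $R_q^m$.\\
TASK: & Distinguish the two cases with advantage at least $1/2$ for all large $n$.
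\end{tabular}}
\end{center}

\begin{hypK}
For every $c$ there is a parameter triple for which $\Key(r,\ell,q)$ has no
randomized algorithm with running time $O(r^{cn})$.
\end{hypK}

\begin{hypD}
For every $c$ there is a parameter triple for which $\Dist(r,\ell,q)$ has no
randomized algorithm with running time $O(r^{cn})$.
\end{hypD}

Exhaustive search takes about $2^{rn}$ steps. The hypotheses only say that the
exponent $rn$ cannot be lowered to $O(n\log r)$ for all triples. The known attacks
suggest an exponent of order $rn/\log r$, see Section~\ref{sec:conclusion}.

\section{The Knapsack Queries}\label{sec:queries}

The problem $\Key$ has few solutions for every matrix $A$. The reason is that the
non-constant terms of $Ax$ leave few choices for its constant term. The argument is
related to the fact that the rotations of one short vector of an ideal lattice are
again short, see e.g.~\cite{PR07}.

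\begin{proposition}\label{prop:count}
For all $A$ and $y$, the vector $\ct(Ax)$ takes at most $(2r+1)^n$ values on the binary
$x$ with $Ax-y\in\Z_q^m$.
\end{proposition}
\begin{proof}
Take any $r$ such vectors $x^0,\dots,x^{r-1}$ and let $u=\sum_i\zeta^ix^i$.
By~\eqref{eq:const},
\[
 \ct(\zeta^{-j}Au)=\ct(Ax^j)+\sum_{i\ne j}\ct(\zeta^{i-j}y)\qquad(0\le j<r).
\]
So $u$ determines all $r$ values $\ct(Ax^j)$. Its $rn$ coefficients lie in $[-r,r]$.
Hence the $r$-th power of the number of values is at most $(2r+1)^{rn}$.
\end{proof}

We now define a query that computes $\ct(Ax)$ in small pieces. The key $x$ is cut into
$k$ parts and the result into $L$ much smaller parts, where
\[
 k=r^3,\qquad L=r^{10}.
\]
The query has a variable for every linear combination of the pieces with small
coefficients. Most of them are not needed for the computation, but they are needed for
the size bound.

Let $M=R^k$, with unit vectors $e_1,\dots,e_k$. Let $M'$ be the direct sum of one copy of
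$M$ for each pair $(w,t)\in[k]\times[L]$, and let $\iota_{w,t}\colon M\to M'$ be the
inclusions. For $t\in[L]$ and $j\in\Z$ put
\[
 \rho_{t,j}=\sum_{w\in[k]}\iota_{w,t}(\zeta^je_w).
\]

\begin{definition}[Knapsack queries]\label{def:query}
There is a variable $X_\lambda$ for each $\lambda\in M$ with $\|\lambda\|_\infty\le r^2$,
and a variable $Y_\nu$ for each $\nu\in M'$ with $\|\nu\|_\infty\le r^{17}$. We write
$V_t=Y_{\rho_{t,0}}$ and $V=(V_1,\dots,V_L)$. We take all of the following dependencies
whose variables exist and whose right side does not occur on the left.
\begin{itemize}
\item[(F1)] $\emptyset\to X_0$, \ $X_\lambda\to X_{-\lambda}$, \
$X_\lambda X_{\lambda'}\to X_{\lambda+\lambda'}$, and the same for the variables $Y_\nu$.
\item[(F2)] $X_\lambda\to X_{\zeta\lambda}$ \ and \ $X_\lambda\to Y_{\iota_{w,t}(\lambda)}$.
\item[(F3)] $\emptyset\to Y_{\rho_{t,j}}$ \ for $t\in[L]$ and $0<|j|<r$.
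\item[(F4)] $\{V_t\mid (w-1)L/k<t\le wL/k\}\to X_{e_w}$ \ for $w\in[k]$.
\end{itemize}
The query $Q_r$ has one atom on $U\cup\{v\}$ for each such dependency $U\to v$, and one
unary \emph{domain atom} for each variable. The query $Q_r^-$ omits the atoms for (F4).
For either query, $\Sigma(\alpha,\beta)$ consists of its dependencies and of the
cardinality bounds $2^\alpha$ and $2^\beta$ on the domain atoms of the $X_\lambda$ and the
$Y_\nu$, respectively.
\end{definition}

We say that a set of variables \emph{determines} a variable if this follows by repeated
use of (F1)--(F3). A variable determined by the empty set is \emph{constant}.

\begin{observation}\label{obs:det}
\begin{enumerate}
\item $X_\lambda$ determines $X_{\zeta^j\lambda}$ and $Y_{\iota_{w,t}(\zeta^j\lambda)}$ for
all $j\in\Z$ and all $w,t$.
\item If $\sum_i\|\lambda_i\|_\infty\le r^2$, then $X_{\lambda_1},\dots,X_{\lambda_s}$
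determine $X_{\pm\lambda_1\pm\dots\pm\lambda_s}$. The same holds for the variables $Y_\nu$
with the bound $r^{17}$.
\item $X_{e_1},\dots,X_{e_k}$ determine all variables, using only \textup{(F1)} and
\textup{(F2)}.
\end{enumerate}
\end{observation}

For the first item note that $\zeta^{2r}=1$. For the last one, build an index by changing
one coefficient by $\pm1$ at a time, always away from zero.

\begin{lemma}\label{lem:encode}
Fix a parameter triple, let $n$ be a multiple of $\ell r^9$, and put
\begin{equation}\label{eq:ab}
 \alpha=\frac{8n\log r}{r^2},\qquad\beta=\frac{2n}{r^9}.
\end{equation}
Given $A$ and $y$, one can compute in time $O(r^{5n})$ databases $\D^-$ for $Q_r^-$ and
$\D$ for $Q_r$ that satisfy $\Sigma(\alpha,\beta)$ and have the following properties.
\begin{enumerate}
\item The answers in $Q_r^-(\D^-)$ correspond to the binary $x$ with $Ax-y\in\Z_q^m$. The
answer for $x$ has $(X_{e_1},\dots,X_{e_k})=x$ and $V=\ct(Ax)$.
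\item $\D^-$ does not depend on $\ct(y)$.
\item $Q_r(\D)$ consists of the answers for the binary $x$ with $Ax+\pack(x)=y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Here $k$ divides $n$ and $L$ divides $m=rn/\ell$. Write $x=(x_1,\dots,x_k)$ with
$x_w\in R^{n/k}$, and write $\Z_q^m=G^L$ with $G=\Z_q^{m/L}$. The $t$-th component of
$\ct(Ax)$ equals $\sum_wf_{w,t}(x_w)$ for additive maps $f_{w,t}\colon R^{n/k}\to G$. For
binary $x$ define the \emph{canonical assignment} by
\[
 X_\lambda=\langle\lambda,x\rangle:=\sum_w\lambda_wx_w,\qquad
 Y_\nu=\sum_{w,t}f_{w,t}(\langle\nu_{w,t},x\rangle),
\]
where $\nu_{w,t}\in M$ are the components of $\nu$. Then $Y_{\rho_{t,j}}$ is the $t$-th
component of $\ct(\zeta^jAx)$.

The domain of $X_{e_w}$ is the set of binary vectors in $R^{n/k}$. The domain of every
other $X_\lambda$ is the set of vectors with coefficients in $[-r^6,r^6]$. It contains the
canonical value because $\|\lambda\|_1\le rk\cdot r^2=r^6$, and its size is
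$(2r^6+1)^{n/r^2}\le2^\alpha$. The domain of $Y_\nu$ is $G$, and
$|G|\le4^{\ell m/L}=2^\beta$.

The relations for (F1) and (F2) are the graphs of the constant $0$, negation, addition,
multiplication by $\zeta$, and $f_{w,t}$, restricted to the domains. All canonical
assignments satisfy these atoms and the domain atoms. By Observation~\ref{obs:det}(3), no
other assignment does. The relation for $\emptyset\to Y_{\rho_{t,j}}$ contains only the
$t$-th component of $\ct(\zeta^jy)$. This defines $\D^-$, and (1) and (2) follow
from~\eqref{eq:const}.

For $\D$, let $y_w$ be the $w$-th of the $k$ equal segments of $\ct(y)$. The relation for
the $w$-th dependency in (F4) consists of the tuples $(y_w-\pack(x_w),x_w)$ for binary
$x_w$. It satisfies the dependency since $\pack$ is injective. As
$\pack(x)=(\pack(x_1),\dots,\pack(x_k))$, these atoms express
$\ct(Ax)+\pack(x)=\ct(y)$. This gives (3).

The number of relations depends only on $r$. Each has at most
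$\max(2^{2\alpha},2^{2\beta})\le r^{4n}$ tuples and is computed in time $r^{4n}n^{O(1)}$.
\end{proof}

\section{The Size Bound}\label{sec:bound}

Proposition~\ref{prop:count} bounds the number of answers on the databases of
Lemma~\ref{lem:encode}. We now show that the dependencies alone give almost the same bound.

\begin{theorem}\label{thm:bound}
Let $\omega$ be a random assignment that obeys \textup{(F1)--(F3)}, with
$H(X_\lambda)\le\alpha$ for all $\lambda$ and $H(Y_\nu)\le\beta$ for all $\nu$. Then
\[
 H(V)\le5r^2\alpha+6r^9\beta .
\]
\end{theorem}

The obvious bounds are $k\alpha=r^3\alpha$ and $L\beta=r^{10}\beta$, so the theorem gains a
factor of order $r$.

As in Proposition~\ref{prop:count}, we take $r$ nearly independent answers. We cannot
form the parts $u_w=\sum_i\zeta^ix^i_w$ of their sum. Instead we use \emph{shares}: we add
a mask to each summand and also record the negated sum of the masks. Each share is a
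variable of a single answer. We then show that the shares carry information $O(k\alpha)$
about the $r$ answers, and that they nevertheless almost determine all $r$ values of $V$.

\subsection{Choosing masks}

A mask should not gain entropy when something is added to it, and it should be nearly
independent of what it hides. Variables with random indices have both properties after
some conditioning.

\begin{definition}[Sample]
Let $(Z_a)$ be jointly distributed random variables indexed by a subset of $\Z^d$. An
\emph{$(s,J,W)$-sample} consists of $sJ$ independent uniform points of
$\{0,\dots,W-1\}^d$, grouped into $J$ blocks of $s$ points, and an independent uniform
\emph{block number} $h\in[J]$. Its \emph{masks} are the points $a_1,\dots,a_s$ of block
$h$. Its \emph{prefix} $P$ is the tuple of the $Z_a$ for the points in blocks
$1,\dots,h-1$. Its \emph{pool} is the tuple of the $Z_a$ for all $sJ$ points.
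\end{definition}

Entropies are always computed for a fixed sample, and $\E$ averages over the sample.

\begin{lemma}\label{lem:sample}
Suppose that all variables $Z_a$ below exist and have entropy at most $\gamma$. Let $F$ be a
random variable that does not depend on the choice of the sample.
\begin{enumerate}
\item For fixed $\sigma_1,\dots,\sigma_s\in\Z^d$ with $\|\sigma_i\|_1\le\sigma$,
\[
 \E\Big[\sum_{i=1}^sH(Z_{a_i+\sigma_i}\mid P,F)-H(Z_{a_1},\dots,Z_{a_s}\mid P,F)\Big]
 \le s\gamma\Big(\frac{\sigma}{W}+\frac1J\Big).
\]
\item Let $T$ be a random variable with $H(T)\le\eta$, possibly on an extension of the
probability space. It may depend on the points of the sample, but not on $h$. Then
$\E\,I(Z_{a_1},\dots,Z_{a_s};T\mid P,F)\le\eta/J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\delta_p$ be the expectation of $H(Z_{a'_0}\mid Z_{a'_1},\dots,Z_{a'_p},F)$ for
independent uniform points $a'_0,\dots,a'_p$. Then
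$\gamma\ge\delta_0\ge\delta_1\ge\dots\ge0$. Fix $h$. The point $a_i$ is independent of the
earlier blocks, and $a_i+\sigma_i$ has total variation distance at most $\sigma/W$ from
$a_i$. So the sum has expectation at most $s(\delta_{(h-1)s}+\gamma\sigma/W)$. By the chain
rule, the subtracted term has expectation
$\sum_{p=(h-1)s}^{hs-1}\delta_p\ge s\delta_{hs}$. The average of
$\delta_{(h-1)s}-\delta_{hs}$ over $h\in[J]$ is at most $\gamma/J$.

(2) Fix the points. By the chain rule, the terms for $h=1,\dots,J$ add up to the mutual
information between the pool and $T$ given $F$. This is at most $\eta$.
\end{proof}

\subsection{Copies and shares}

Fix $\omega$ as in Theorem~\ref{thm:bound}, and draw two independent samples.
\begin{itemize}
\item The \emph{$X$-sample} is an $(r,r,r)$-sample for the variables $X_\lambda$. It has masks
$\mu_0,\dots,\mu_{r-1}$ and prefix $P$. We write $X_\mu=(X_{\mu_0},\dots,X_{\mu_{r-1}})$.
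\item The \emph{$Y$-sample} is an $(rk,r^5,r^{10})$-sample for the variables $Y_\nu$. It has
masks $b_{iw}$ for $0\le i<r$ and $w\in[k]$, prefix $P'$, and pool $\Pi$. We write $Y_b$ for
the tuple of the $Y_{b_{iw}}$.
\end{itemize}
Put $B=(\Pi,P)$ and $C=(B,X_\mu)$. The tuple $C$ consists of at most $r^2$ variables
$X_\lambda$ and $r^9$ variables $Y_\nu$, so
\begin{equation}\label{eq:C}
 H(C)\le r^2\alpha+r^9\beta .
\end{equation}

For fixed samples, we make copies of $\omega$ in two rounds.
\begin{enumerate}
\item Draw a value of $C$. Then draw $\omega^0,\dots,\omega^{r-1}$ independently from the
distribution of $\omega$ conditioned on this value. Call the resulting tuple $\bar\omega$.
Superscripts indicate the copy in which a variable is read. Put
\[
 \bar V=(V^0,\dots,V^{r-1}),\qquad U_w=(X^0_{e_w},\dots,X^{r-1}_{e_w}).
\]
\item Given $\bar\omega$, draw independently for each $w\in[k]$ a tuple
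$(\omega^{w,0},\dots,\omega^{w,r-1})$ from the distribution of $\bar\omega$ conditioned on
the value of $(B,U_w)$.
\end{enumerate}
Every copy has the distribution of $\omega$. Therefore two copies that agree on some
variables also agree on everything these determine. By construction:
\begin{itemize}
\item[(C1)] All copies agree on $B$.
\item[(C2)] For each $w$, the copies $\omega^{w,0},\dots,\omega^{w,r-1}$ agree on $X_\mu$.
\item[(C3)] The copies $\omega^{w,i}$ and $\omega^i$ agree on $X_{e_w}$.
\end{itemize}
The second round gives each part $w$ its own values of the masks. Neither round depends on
the block number of the $Y$-sample.

It is convenient to treat the negated sum of the masks as a share with number $r$. So we set
$\omega^r=\omega^0$, $\omega^{w,r}=\omega^{w,0}$, and
\[
 \mu_r=-\sum_{i<r}\mu_i,\qquad g_{iw}=\zeta^ie_w\ \ (i<r),\qquad g_{rw}=0 .
\]
The shares are
\[
 S_w=\big(X^{w,i}_{\mu_i+g_{iw}}\big)_{0\le i\le r},\qquad S=(S_1,\dots,S_k).
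\]
These variables exist, since their indices have maximum norm at most $r^2$. We first show
that they reveal little.

\begin{lemma}\label{lem:little}
$\E\,I(\bar V;S\mid B)\le4k\alpha$.
\end{lemma}
\begin{proof}
Given $\bar\omega$, the $S_w$ are independent, and the distribution of $S_w$ depends only on
$(B,U_w)$. Hence
\[
 I(\bar V;S\mid B)\le H(S\mid B)-H(S\mid\bar\omega)
 \le\sum_w\big(H(S_w\mid B)-H(S_w\mid U_w,B)\big).
\]
Fix $w$. The joint distribution of $(S_w,U_w,B)$ does not change if we read $S_w$ in the
copies $\omega^i$ instead of $\omega^{w,i}$, and we do so. Subadditivity gives
\[
 H(S_w\mid B)\le\alpha+\sum_{i<r}H(X_{\mu_i+g_{iw}}\mid B).
\]
The variables $X_{\mu_i+g_{iw}}$ and $X_{e_w}$ determine $X_{\mu_i}$. So the common value of
$X_\mu$ is a function of $(S_w,U_w)$, and
\[
 H(S_w\mid U_w,B)\ge H(X_\mu\mid U_w,B)=H(X_\mu\mid B)-I(X_\mu;U_w\mid B).
\]
The entries of $U_w$ are independent given $C$. Therefore
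\[
 I(X_\mu;U_w\mid B)=H(U_w\mid B)-H(U_w\mid C)
 \le r\,H(X_{e_w}\mid B)-r\,H(X_{e_w}\mid C)=r\,I(X_\mu;X_{e_w}\mid B).
\]
Thus the term for $w$ is at most
\[
 \alpha+\Big[\sum_{i<r}H(X_{\mu_i+g_{iw}}\mid B)-H(X_\mu\mid B)\Big]
 +r\,I(X_\mu;X_{e_w}\mid B).
\]
This expression refers only to $\omega$. Fix the $Y$-sample and apply
Lemma~\ref{lem:sample} to the $X$-sample, with $F=\Pi$ and $\sigma=1$. The bracket has
expectation at most $r\alpha(1/r+1/r)=2\alpha$. The last term has expectation at most
$r\cdot\alpha/r=\alpha$.
\end{proof}

Next we show that the shares almost determine $\bar V$. Shares for different $w$ lie in
different copies, so we cannot add them. The $Y$-sample lets us move them back to the copies
$\omega^i$, one small component at a time.

\begin{lemma}\label{lem:much}
$\E\,H(\bar V\mid S,B)\le5L\beta$.
\end{lemma}
\begin{proof}
The tuple $\bar V$ has $rL$ entries. Fix one of them, $\tau=V_t^j$ with $t\in[L]$ and
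$0\le j<r$. It suffices to show that $\E\,H(\tau\mid S,B)\le5\beta/r$.

For $0\le i\le r$ and $w\in[k]$ put
\[
 \hat g_{iw}=\iota_{w,t}(\zeta^{-j}g_{iw}),\qquad
 \hat\mu_{iw}=\iota_{w,t}(\zeta^{-j}\mu_i),\qquad
 b_{rw}=-\sum_{i<r}b_{iw}.
\]
Then
\begin{equation}\label{eq:sums}
 \sum_{i=0}^r\hat\mu_{iw}=\sum_{i=0}^rb_{iw}=0,\qquad
 \sum_w\hat g_{iw}=\begin{cases}\rho_{t,i-j}&\text{if }i<r,\\0&\text{if }i=r.\end{cases}
\end{equation}
The maximum norms of all the vectors $b_{iw}$, $\hat\mu_{iw}$, $\hat g_{iw}$ add up to at most
$2r^{14}+4r^6\le3r^{14}$. Each of them occurs at most twice in any sum that we form below. As
$6r^{14}\le r^{17}$, Observation~\ref{obs:det}(2) always applies. Moreover, for all
$i\le r$, the variable $Y_{b_{iw}}$ is determined by $\Pi$, the variable $Y_{\hat\mu_{iw}}$ by
$X_\mu$, and the variable $Y_{\hat g_{iw}}$ by $X_{e_w}$.

Consider the tuples
\[
 \Gamma=\big(Y^i_{\hat g_{iw}}\big)_{i<r,\,w},\qquad
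 \Theta=\big(Y^i_{b_{iw}+\hat g_{iw}}\big)_{i\le r,\,w},\qquad
 T=\big(Y^{w,i}_{\hat\mu_{iw}+\hat g_{iw}}\big)_{i\le r,\,w}.
\]
By Observation~\ref{obs:det}(1), $T$ is a function of $S$.

\smallskip\noindent
\emph{Step 1: $\tau$ is a function of $\Gamma$, and also a function of $\Theta$.}
The first claim holds because $\sum_w\hat g_{jw}=\rho_{t,0}$. For the second, let
$b_i=\sum_wb_{iw}$. For $i\ne j$, the variable with index $\sum_w\hat g_{iw}$ is constant by
\eqref{eq:sums}, (F1) and (F3). So the entries of $\Theta$ with this $i$ give $Y^i_{b_i}$. Since
$\Pi$ determines $Y_{b_i}$, this value equals $Y^j_{b_i}$ by (C1). As
$\sum_{i=0}^rb_i=0$, these values give $Y^j_{b_j}$. Finally,
$\rho_{t,0}=\sum_w(b_{jw}+\hat g_{jw})-b_j$, so we obtain $\tau$.

Since $T$ and $P'$ are functions of $(S,B)$, it follows that
\begin{equation}\label{eq:step1}
 H(\tau\mid S,B)\le H(\tau\mid T,P')\le I(\Theta;\Gamma\mid T,P')
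 =H(\Theta\mid T,P')-H(\Theta\mid\Gamma,T,P').
\end{equation}

\smallskip\noindent
\emph{Step 2: the first term.}
The variable $Y_{b_{iw}+\hat g_{iw}}$ is determined by $\Pi$ and $X_{e_w}$. By (C1) and (C3)
it has the same value in $\omega^i$ and in $\omega^{w,i}$. It is therefore a function of the
entry $Y^{w,i}_{\hat\mu_{iw}+\hat g_{iw}}$ of $T$ and of $Y^{w,i}_{b_{iw}-\hat\mu_{iw}}$. The
latter variable is determined by $\Pi$ and $X_\mu$, so by (C1) and (C2) we may read it in
$\omega^{w,0}$. There, by~\eqref{eq:sums}, the variable for $i=r$ is determined by those for
$i<r$. Thus $\Theta$ is a function of $T$ and the $rk$ variables
$Y^{w,0}_{b_{iw}-\hat\mu_{iw}}$ with $i<r$. By (C1), $P'$ can also be read in
$\omega^{w,0}$. Hence
\begin{equation}\label{eq:step2}
 H(\Theta\mid T,P')\le\sum_{i<r,\,w}H(Y_{b_{iw}-\hat\mu_{iw}}\mid P').
\end{equation}

\smallskip\noindent
\emph{Step 3: the second term.}
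The common value of $Y_b$ is a function of $(\Theta,\Gamma)$. Hence
\begin{equation}\label{eq:step3}
 H(\Theta\mid\Gamma,T,P')\ge H(Y_b\mid\Gamma,T,P')=H(Y_b\mid P')-I(Y_b;\Gamma,T\mid P').
\end{equation}

Together, \eqref{eq:step1}--\eqref{eq:step3} give
\[
 H(\tau\mid S,B)\le
 \Big[\sum_{i<r,\,w}H(Y_{b_{iw}-\hat\mu_{iw}}\mid P')-H(Y_b\mid P')\Big]
 +I(Y_b;\Gamma,T\mid P').
\]
Fix the $X$-sample and apply Lemma~\ref{lem:sample} to the $Y$-sample, with trivial $F$.
The bracket refers only to $\omega$. For $i<r$ we have
$\|\hat\mu_{iw}\|_1=\|\mu_i\|_1\le r\cdot rk=r^5$. So the bracket has expectation at most
$r^4\beta(r^{-5}+r^{-5})=2\beta/r$. The pair $(\Gamma,T)$ does not depend on the block number
of the $Y$-sample, and it has entropy at most $(2r+1)k\beta\le3r^4\beta$. So the last term has
expectation at most $3\beta/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The copies $\omega^0,\dots,\omega^{r-1}$ are independent given $C$. With~\eqref{eq:C}, for all
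samples,
\[
 H(\bar V\mid B)\ge H(\bar V\mid C)=r\,H(V\mid C)\ge r\big(H(V)-r^2\alpha-r^9\beta\big).
\]
On the other hand, $H(\bar V\mid B)=I(\bar V;S\mid B)+H(\bar V\mid S,B)$. By
Lemmas~\ref{lem:little} and~\ref{lem:much}, this has expectation at most
$4r^3\alpha+5r^{10}\beta$. Dividing by $r$ proves the theorem.
\end{proof}

\begin{corollary}\label{cor:eb}
Let $\Sigma=\Sigma(\alpha,\beta)$ with $\alpha,\beta$ as in~\eqref{eq:ab}. Then
$\eb_V(Q_r^-,\Sigma)\le r^{52n}$ and $\eb(Q_r,\Sigma)\le r^{52n}$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:bound} gives $H(V)\le40n\log r+12n\le52n\log r$. If the assignment also obeys
(F4), then by Observation~\ref{obs:det}(3) all variables are functions of $V$.
\end{proof}

\section{Join Queries}\label{sec:joins}

A $c$-optimal algorithm for $Q_r$ has time $r^{O(cn)}$ to search among $2^{rn}$ keys. The
following lemma needs no hypothesis.

\begin{lemma}\label{lem:key}
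Suppose that a $c$-optimal algorithm decides whether $Q_r(\D)$ is empty. Then for every
parameter triple $(r,\ell,q)$, the problem $\Key(r,\ell,q)$ can be solved in randomized time
$O(r^{54cn})$.
\end{lemma}
\begin{proof}
Append zero columns to $A$ until $n$ is a multiple of $\ell r^9$, and append the corresponding
number of zero rows to $A$ and $y$. This increases $n$ by a constant. The original solutions are
the new solutions whose added entries are zero. Compute $\D$ by Lemma~\ref{lem:encode}, and delete
from the domains of the $X_{e_w}$ all values with a nonzero added entry. Deleting tuples preserves
$\Sigma(\alpha,\beta)$.

If $Q_r(\D)$ is empty, there is no solution. Otherwise, for $w=1,\dots,k$, try the values of
$X_{e_w}$ in turn, and restrict its domain to the first one for which the result stays nonempty.
By Lemma~\ref{lem:encode}(3), the chosen values form a solution.

This takes $O(2^n)$ emptiness tests. We repeat each test $O(n)$ times and take the majority, so
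that all outcomes are correct with probability at least $2/3$. By Corollary~\ref{cor:eb}, one run
takes time $O(r^{52cn})$. The total is $O(n2^nr^{52cn})=O(r^{54cn})$.
\end{proof}

Applying Hypothesis~K with the constant $54c$, we obtain our main result.

\begin{theorem}\label{thm:joins}
Assume Hypothesis~K. For every $c\ge1$ there is a self-join-free join query $Q$ with functional
dependencies such that no randomized algorithm decides whether $Q(\D)$ is empty in time
\[
 O\big((\|\D\|+\eb(Q,\Sigma))^c\big).
\]
In particular, there is no worst-case optimal join algorithm under functional dependencies and
cardinality constraints.
\end{theorem}

Since the theorem concerns emptiness, it also applies to Boolean queries. It excludes every
width measure that is at most the logarithm of the entropic bound from being the exponent of
their evaluation time, even up to a constant factor.

\section{Rules with Projection}\label{sec:rules}

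Computing a projection exactly is hard for a simple reason: a Boolean query has at most one
answer and can express the clique problem. This is why PANDA computes a model, which may contain
false positives. Within the polymatroid bound a model can always be found. We show that this fails
for the entropic bound. The query is now $Q_r^-$, whose atoms have arity at most three.

\begin{lemma}\label{lem:dist}
Suppose that a $c$-optimal algorithm computes a model of $\mathit{Ans}(V)\leftarrow Q_r^-$. Then
for every parameter triple $(r,\ell,q)$, the problem $\Dist(r,\ell,q)$ can be solved in
randomized time $O(r^{54cn})$.
\end{lemma}
\begin{proof}
If $2^r\le r^{53c}$, we try all binary $x$ and accept if $y=Ax$ for one of them. This takes time
$2^{rn}n^{O(1)}=O(r^{54cn})$. A uniform $y$ is accepted with probability at most
$2^{rn}/q^{rm}\le2^{rn-r^2n}=o(1)$.

Now let $2^r>r^{53c}$. Pad $A$ and $y$ with zeros as in Lemma~\ref{lem:key}, compute $\D^-$, and
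run the algorithm. By Corollary~\ref{cor:eb} it stops after $O(r^{52cn})$ steps, so it outputs
$O(r^{52cn})$ tuples. Accept if the padded vector $\ct(y)$ is among them.

If $y=Ax$ for a binary $x$, then every model contains this vector, by Lemma~\ref{lem:encode}(1). So
we accept with probability at least $2/3$. If $y$ is uniform, then before padding $\ct(y)$ is
uniform on a set of size $q^m\ge2^{rn}$. By Lemma~\ref{lem:encode}(2) it is independent of the
output. So we accept with probability $O(r^{52cn}/2^{rn})=o(1)$.
\end{proof}

\begin{theorem}\label{thm:rules}
Assume Hypothesis~D. For every $c\ge1$ there is a rule $\mathit{Ans}(V)\leftarrow Q$ with
functional dependencies and atoms of arity at most three such that no randomized algorithm
computes a model in time $O((\|\D\|+\eb_V(Q,\Sigma))^c)$.
\end{theorem}
\begin{proof}
Apply Hypothesis~D with the constant $54c$, and then Lemma~\ref{lem:dist}.
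\end{proof}

\section{Relationship with Lattice Problems and Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:bound} and the two reductions are unconditional. Theorems~\ref{thm:joins}
and~\ref{thm:rules} depend on our hypotheses, so we explain where these come from.

The map $x\mapsto Ax$ on short vectors is the module version~\cite{LS15} of Micciancio's
generalized compact knapsack~\cite{Micciancio07}. Hypothesis~D is a quantitative form of the
assumption that this map is a pseudorandom generator. For subset sum, that assumption goes back to
Impagliazzo and Naor~\cite{IN96}. It is also the dual form of learning with errors, here with
binary errors, see~\cite{MM11} for the case without a ring.

Hypothesis~K concerns an encryption of a key under itself. Assumptions of this kind are known as
circular security and underlie bootstrapping in fully homomorphic
encryption~\cite{Gentry09,BGV12}. There the ciphertext contains noise, but for suitable parameters
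this makes no difference. Let $\ell=r^2$, let $q$ be a prime between $4^\ell/2$ and $4^\ell$, and put
$\Delta=\lfloor q/2^\ell\rfloor$. A Module-LWE encryption of the binary key $x$ under itself is
\[
 \big(A,\ Ax+e+\Delta\cdot\pack(x)\big).
\]
If the coefficients of $e$ are bounded by a constant, there are $2^{O(rm)}=2^{O(n)}$ choices for
$e$. Subtracting $e$ and dividing by $\Delta$ modulo $q$ leaves an instance of $\Key$. So if
Hypothesis~K fails, then for every such ciphertext one can find a matching key and noise in time
$r^{O(n)}$, although the key has $rn$ bits. Note that Hypothesis~K asks only for worst-case
hardness.

Our knapsacks have density $\Theta(1/r)$. The strongest attacks on low-density knapsacks that we
know are those of Kirchner and Fouque~\cite{KF15}, see also~\cite{LV26}. They divide the exponent by
about the logarithm of the inverse density. For the parameters above this suggests time
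$2^{\Theta(rn/\log r)}$, whereas refuting either hypothesis requires $2^{O(n\log r)}$. This is
evidence and not a proof. Since the modulus is constant, the known reductions from worst-case
lattice problems do not give our hypotheses. Since $A$ is dense, we also know no implication in
either direction between them and the complexity of sparse problems such as 3-SAT. The recent
refutation of the 3SUM and APSP hypotheses~\cite{AV26}, which we do not use, is a reason to treat
any quantitative assumption with care.

An unconditional version of Theorem~\ref{thm:joins} is out of reach. Deciding emptiness is in
$\wone$ when parameterized by the size of the query~\cite{PY99}. So if $\FPT=\wone$, there is a
single $c$ for which every query has a $c$-optimal emptiness test. The main question left open is
whether the converse holds. A first step would be to prove Theorem~\ref{thm:joins} from
Hypothesis~D.

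Finally, the size of $Q_r$ is exponential in a polynomial in $r$, and its dependencies are highly
cyclic. It would be interesting to find small queries without a worst-case optimal algorithm, and
to describe larger classes of dependencies for which the entropic bound can still be met.

\end{document}
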